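\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\Lie}{\mathcal L}
\newcommand{\euc}{g_{\rm euc}}
\newcommand{\hr}{\hat r}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Vol}{Vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mtheorem}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\numberwithin{equation}{section}

\begin{document}

\title[Totally geodesic boundaries of Einstein $4$-manifolds]{Every closed oriented $3$-manifold is the totally geodesic boundary of an Einstein $4$-manifold}
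\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed oriented $3$-manifold is the totally geodesic boundary of a compact oriented Einstein $4$-manifold with negative Einstein constant. Thus every closed orientable spatial topology occurs in a real tunneling geometry. The metrics are obtained by closing the cusps of a hyperbolic $4$-manifold with geodesic boundary, in such a way that halves of Schwarzschild gravitational instantons bubble off along the boundary.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of the Main Theorem}

Let $(W,g)$ be a compact $4$-manifold with $\Ric(g)=\lambda g$ whose boundary $Y$ is totally geodesic. Gibbons and Hartle \cite{GH} introduced these spaces as the Riemannian parts of \emph{real tunneling geometries}. The boundary is a time-symmetric initial data set for the Lorentzian Einstein equations, and $W$ describes the creation of the resulting universe. The basic existence question is which closed $3$-manifolds $Y$ can occur.

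By the Gauss equation, $Y$ has scalar curvature $2\lambda$. This is a severe topological restriction if $\lambda\geq0$. For instance, it rules out every hyperbolic $3$-manifold, so the recent positive Einstein metrics of \cite{CS,LS,Oz} cannot help in general. If $\lambda<0$, it is no restriction at all. Following Gibbons \cite{Gi}, most work on this case has concerned hyperbolic $W$; see \cite{RT,KMT} for examples. Then $Y$ has to be hyperbolic, and Long and Reid \cite{LR} showed that its $\eta$-invariant has to be an integer. The work closest to ours is that of Anderson, Carlip, Ratcliffe, Surya and Tschantz \cite{ACRST}. They applied Anderson's Einstein Dehn filling \cite{An06,Ba} to cusped hyperbolic $4$-manifolds with geodesic boundary. This method requires long filling slopes, so the boundaries are long Dehn fillings of certain cusped hyperbolic $3$-manifolds. In particular, they are aspherical.

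We show that there is no restriction on an oriented $Y$.

\begin{mtheorem}
Let $Y$ be a closed oriented $3$-manifold, not necessarily connected. Then there are a compact connected oriented $4$-manifold $W$ with $\partial W=Y$ and a smooth metric $g$ on $W$ such that $\Ric(g)=-3g$ and $\partial W$ is totally geodesic. For each $Y$ there are infinitely many pairwise non-isometric such $(W,g)$.
\end{mtheorem}

In particular, any two closed oriented $3$-manifolds are joined by a connected Einstein cobordism with totally geodesic boundary.

The analytic part of the proof removes the length condition from Dehn filling on the boundary. Let $Z$ be a complete connected oriented hyperbolic $4$-manifold of finite volume with nonempty totally geodesic boundary. We call $Z$ \emph{admissible} if each of its cusp sections is either a closed flat $3$-manifold with holonomy of order at most $2$, or a Riemannian product $T^2\times[0,l]$. A cusp of the second kind contains two cusps of $\partial Z$.

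\begin{theorem}\label{t:fill}
Let $Z$ be admissible. For every cusp with section $T^2\times[0,l]$, choose an arbitrary primitive class $e\in H_1(T^2,\Z)$, and Dehn fill both corresponding cusps of $\partial Z$ along $e$. Then the resulting closed $3$-manifold satisfies the conclusion of the Main Theorem.
\end{theorem}

\subsection{Possible extensions}

We do not treat non-orientable $Y$. We also do not know whether every null-cobordant manifold of dimension at least $4$ is the totally geodesic boundary of a compact Einstein manifold. Our argument relies on the fact that Dehn surgery produces all oriented $3$-manifolds. Finally, we prescribe neither the topology of $W$ nor the metric on $Y$.

\subsection{Outline of the proof}

To deduce the Main Theorem from Theorem \ref{t:fill}, we need a surgery presentation of $Y$ whose cusps can be matched in pairs, slopes included. We find one on a symmetric array of rods in $T^3$. We then build $Z$ from ideal $24$-cells, using Martelli's thickening of octahedral $3$-manifolds \cite{Ma} and the device of closing unwanted boundary components by free involutions \cite{KMT}.

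To prove Theorem \ref{t:fill}, we work on the double of $Z$. We complete $e$ to a basis $e,f$ and first perform Anderson's filling along the long slope $f+Ne$. Put $\delta=1/N$. The core torus of the filling has diameter of order $\delta$, but the circles of class $e$ near it have length of order $\delta^2$. In each mirror we replace a neighborhood $S^1\times B^3$ of one of these circles by the Schwarzschild instanton $\R^2\times S^2$. On the mirror this changes the filling slope from $f+Ne$ to $e$. So $N$ is a large parameter which is invisible in the topology of the boundary.

The gluing is obstructed by the translations of the instanton. To leading order, the obstruction is the gradient of the logarithm of the length of the chosen circle. This length has a nondegenerate minimum on the core, so a degree argument finds a position at which the obstruction vanishes.

Surgery along short circles by means of the Schwarzschild metric is due to Anderson \cite{An92}, who used it to construct almost Ricci-flat metrics; see also the gluing proposal in \cite[\S7]{An08}. Kerr and Schwarzschild pieces appear in the recent constructions \cite{Kerr,LeR}, and \cite{LeR} also uses the translation mode as a cokernel. Our global estimate starts from Koiso's identity \cite{Ko}, as in \cite{FP}. The weights near a collapsing circle resemble those of \cite{Fo}. We compute the obstruction as a flux integral, as in \cite{Bi,BK}.

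\section{Building blocks}

\subsection{Surgery on rods in the $3$-torus}

Consider the three disjoint families of lines
\[
\cR_1=\R\times\Z\times(\Z+\tfrac12),\qquad
\cR_2=(\Z+\tfrac12)\times\R\times\Z,\qquad
\cR_3=\Z\times(\Z+\tfrac12)\times\R .
\]
For an even integer $k$, they project to $3k^2$ circles in $\R^3/k\Z^3$, which we call \emph{rods}. Let $\Omega=\Omega_k$ be their complement. Surgery coefficients refer to the longitudes given by parallel straight lines.

\begin{lemma}\label{l:surgery}
Let $Y$ be a closed connected oriented $3$-manifold. For every large even $k$, $Y$ is a Dehn filling of $\Omega_k$ with coefficients in $\{0,1,-1,\infty\}$, where $1$ and $-1$ occur equally often, $0$ occurs twice, and $\infty$ occurs a positive even number of times.
\end{lemma}

\begin{proof}
By the Lickorish--Wallace theorem, $Y$ is obtained by surgery with coefficients $\pm1$ on the closure of a pure braid in $S^3$ \cite[\S\S9.I, 10.K]{Ro}. Add a split Hopf link with coefficients $0$ and $1$. Then add split unknots with coefficients $\pm1$ until both signs occur equally often. This does not change $Y$, and the link is still the closure of a pure braid $\gamma$, say on $n$ strands.

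In $T^2=\R^2/k\Z^2$ put
\[
p_i=(i,i+\tfrac12),\qquad \alpha_j=\{x_2=j\},\qquad \beta_j=\{x_1=j-\tfrac12\}.
\]
There is a vertical rod over each $p_i$. There are horizontal rods over $\alpha_j$ at all heights in $\Z+\frac12$, and over $\beta_j$ at all integer heights. Let $a_i$ and $b_i$ be the pure braids on $p_0,\dots,p_n$ which move $p_i$ once around $T^2$, parallel to the first and second axis respectively.

These $2n+2$ braids generate the pure braid group of $T^2$; compare \cite{Bir}. Indeed, by induction it suffices to generate the braids in which only $p_n$ moves. These come from $\pi_1(T^2\setminus\{p_0,\dots,p_{n-1}\},p_n)$. This group is generated by $a_n$, $b_n$ and, for each $j<n$, the loop which runs left to $x_1=j$, runs down to $p_j$, encircles $p_j$ and returns. The paths of $a_n$ and $b_j$ cross exactly once, at the corner of this arc. Hence this loop is the commutator of $a_n^{-1}$ and $b_j$, up to inversion.

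Place $\gamma$ in a disc $D$ which contains $p_1,\dots,p_n$ and avoids $p_0$, $\alpha_0$ and $\beta_0$. Write it as a word in the $a_i^{\pm1},b_i^{\pm1}$. The same word works for all large $k$. If its $m$-th letter is $a_i^{\pm1}$, assign opposite coefficients $\pm1$ to the rods over $\alpha_i,\alpha_{i+1}$ at height $m+\frac12$. If it is $b_i^{\pm1}$, do the same for $\beta_i,\beta_{i+1}$ at height $m$.

Each such pair of surgeries cuts along a horizontal torus and reglues by two opposite Dehn twists. Their product is the end of the isotopy which slides the annulus between the two curves once around $T^2$. This isotopy is a translation near every $p_j$. So the surgeries do not change the ambient manifold. With the right signs, they turn the vertical rods over $p_0,\dots,p_n$ into the braid given by our word, with longitudes given by push-off along a constant horizontal vector. After a braid isotopy, the rod over $p_0$ is vertical and the others form $\gamma$.

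Next, assign $1$ and $-1$ to the rods over $\beta_0$ and $\alpha_0$ at heights $0$ and $\frac12$, and assign $0$ to the rod over $p_0$. The result is $S^3$ with the open book of the figure-eight knot. The monodromy is the identity on a disc containing $D$ and $p_0$. Thus $D\times S^1$ is a zero-framed neighborhood of a meridian of the binding. So the rods over $p_1,\dots,p_n$ form the closure of $\gamma$ with its Seifert framings. Give them the coefficients which produce $Y$, and give all remaining rods the coefficient $\infty$. The number of these is even because $3k^2$ is even.
\end{proof}

The complement of the three rods in $\R^3/\Z^3$ is the complement of the Borromean rings. It is hyperbolic and consists of two regular ideal octahedra, each face of one being glued to a face of the other \cite[\S2]{HP}. Hence $\Omega$ is tessellated by regular ideal octahedra, none of which is glued to itself. We give all its cusp tori the same small area.

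\begin{lemma}\label{l:sym}
The manifold $\Omega$ has the following isometries. All of them take meridians to meridians and longitudes to longitudes, up to sign.
\begin{enumerate}
\item For any two cusps $i,j$, there is an orientation-reversing isometry $\psi_{ij}$ taking $i$ to $j$. It changes the sign of surgery coefficients.
\item There is a free orientation-reversing isometric involution $\iota$. On each cusp that it preserves, it fixes the class of the meridian and reverses that of the longitude.
\end{enumerate}
\end{lemma}

\begin{proof}
Integer translations and cyclic permutations of the coordinates act transitively on the rods, and $-\mathrm{Id}$ preserves the union of the rods. So (1) follows from Mostow--Prasad rigidity.

Since $k$ is even, all fixed points of $x\mapsto(0,0,1)-x$ on $\R^3/k\Z^3$ lie on $\cR_1$. This involution is therefore free on $\Omega$, and it acts on invariant cusps as stated. The quotient is an aspherical manifold, so its fundamental group is a torsion-free extension of $\pi_1\Omega$. By Mostow--Prasad rigidity this extension is a lattice in $\mathrm{Isom}(\mathbb H^3)$, which gives (2).
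\end{proof}

\subsection{A hyperbolic $4$-manifold with paired cusps}

\begin{proposition}\label{p:Z}
Every closed oriented $3$-manifold arises from an admissible $Z$ by a filling as in Theorem \ref{t:fill}.
\end{proposition}

\begin{proof}
\emph{Step 1: thickening.} The regular ideal $24$-cell is right-angled. Its facets are regular ideal octahedra, and its vertex links are cubes. Label the facets by the unit Hurwitz quaternions, so that two facets are adjacent exactly when their inner product is $\frac12$. We name them as follows:
\[
\begin{array}{ccccc}
\text{bottom}&\text{sides}&\text{roofs}&\text{upper facets}&\text{lid}\\[2pt]
-1&\frac12(-1\pm\mathbf i\pm\mathbf j\pm\mathbf k)&\pm\mathbf i,\pm\mathbf j,\pm\mathbf k&\frac12(1\pm\mathbf i\pm\mathbf j\pm\mathbf k)&1 .
\end{array}
\]
The sides correspond to the triangles of the bottom. At each of the six vertices of the bottom, the link has four sides, and a roof opposite to the bottom. Twelve further vertices lie on exactly two sides, which are adjacent. These vertices correspond to the edges of the bottom. The last six vertices lie on no side.

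Following \cite{Ma}, place a $24$-cell on every octahedron of $\Omega$, and extend the face pairings of $\Omega$ to isometries between sides. Four cells meet around each edge of $\Omega$, with trivial return map. We obtain an oriented hyperbolic $4$-manifold $U$ with right-angled corners and bottom facet $\Omega$.

A cusp $i$ of $\Omega$ lies in a cusp of $U$ with section $T^2\times I$. The other end of this section lies on a facet $c_i$ of $U$ made of roofs. A roof meets only the four sides at its own bottom vertex, so the facets $c_i$ are distinct. All other cusp sections of $U$ are rectangular boxes, made of four cubes or of one.

No facet of $U$ is adjacent to itself. This is clear for lids, and two roofs are never adjacent. An upper facet meets exactly one side, so the upper facets of $U$ correspond to the triangles of $\Omega$. Two faces of one octahedron are distinct triangles of $\Omega$, which settles this case too.

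\emph{Step 2: removing the corners.} Let $\mathcal C$ be the set of facets of $U$ other than the bottom. In $U\times(\Z/2)^{\mathcal C}$, glue $U\times\{v\}$ to $U\times\{v+c\}$ along $c$, for all $v$ and all $c\in\mathcal C$. The result $\hat U$ is a connected hyperbolic manifold whose totally geodesic boundary consists of copies $\Omega_v$ of $\Omega$. We orient $U\times\{v\}$ by the parity of the number of nonzero entries of $v$. The cusp $i$ of $\Omega_v$ is joined to the cusp $i$ of $\Omega_{v+c_i}$ by a product $T^2\times I$. Adjacent faces of a box lie in different facets of $U$, so the cusp sections lying over boxes are products of three circles.

\emph{Step 3: pairing the cusps.} Apply Lemma \ref{l:surgery} to all components of $Y$, with the same $k$, and take one copy of $\hat U$ for each component. Put the surgery coefficients on the cusps of the copies of $\Omega_0$. Divide all these cusps into pairs $\{i,j\}$ with opposite coefficients, where $-0=0$ and $-\infty=\infty$. Use cusps with coefficient $\infty$ to link all the components. For each pair, glue $\Omega_{c_i}$ to $\Omega_{c_j}$ by $\psi_{ij}$. Close every remaining $\Omega_v$ with $v\neq0$ by the involution $\iota$.

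The result $Z$ is connected. It is oriented, because $\Omega_{c_i}$ and $\Omega_{c_j}$ have the same parity and the gluing maps reverse the orientation of $\Omega$. It is complete, because the gluing maps preserve our cusp tori. Its boundary consists of the copies of $\Omega_0$. Two paired cusps of $\partial Z$ are the ends of a product $T^2\times[0,l]$ which identifies them by $\psi_{ij}$. So their filling slopes define the same class $\pm e$.

It remains to consider the closed cusp sections built from copies of $T^2\times I$. In the frame given by the meridian, the longitude and $I$, all gluing maps are diagonal with entries $\pm1$. If the copies form a cycle, the holonomy is generated by one such matrix. Otherwise they form a chain closed at both ends by $\iota$, and the holonomy is generated by $\mathrm{diag}(1,-1,-1)$. Thus $Z$ is admissible.
\end{proof}

\subsection{The long Dehn filling}\label{ss:tube}

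From now on $Z$ and the slopes $e$ are as in Theorem \ref{t:fill}. Let $M$ be the double of $Z$, and let $\Theta$ be its reflection.

\begin{convention}
We let $N$ be a large integer and put $\delta=1/N$ and $\Lambda=|\log\delta|$. Constants are independent of $N$ and of the positions introduced in Section \ref{s:glue}. We fix a smooth function $\chi:\R\to[0,1]$ which equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. For a metric $g$ we write
\[
Lh=\tfrac12\nabla^*\nabla h-\mathring Rh,\qquad Bh=-\dv h+\tfrac12 d\tr h,\qquad \dv^*\xi=\mathrm{Sym}\,\nabla\xi,
\]
where $\mathring Rg=\Ric$. If $g$ is Ricci-flat, the linearized Ricci operator is $D\Ric=L-\dv^*B$.
\end{convention}

Each cusp section of $M$ has the form $(\R^2\times\R)/\Pi$. Here $\Pi$ consists of maps $(u,v)\mapsto(\pm u+u_0,v+v_0)$, and those with $v_0=0$ form a lattice $\Z e\oplus\Z f$ of translations. In a $\Theta$-invariant cusp we take $e$ to be the given slope. Then $\Pi$ is generated by this lattice and $v\mapsto v+2l$, and $\Theta$ is $v\mapsto-v$. The other cusps are exchanged in pairs by $\Theta$, and there we choose $e,f$ equivariantly.

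Put $\sigma=f+Ne$ and $\kappa=4\pi/(3|\sigma|)$, so that $\kappa$ is comparable to $\delta$. Let $(\varphi,t,z)$ be $\kappa$ times orthonormal coordinates, with $\varphi$ along $\sigma$ and $z=\kappa v$. The cusp is the region $r\leq\kappa^{-1}$ in the metric $r^{-2}dr^2+r^2(d\varphi^2+dt^2+dz^2)$. As in \cite{An06}, replace it by the \emph{tube} $1\leq r\leq\kappa^{-1}$ with the metric
\begin{equation}\label{e:tube}
g_0=\frac{dr^2}{V}+V\,d\varphi^2+r^2(dt^2+dz^2),\qquad V=r^2-\frac{\chi(4\kappa r)}{r}.
\end{equation}
Since $V'(1)=3$ and $\sigma$ translates $\varphi$ by $4\pi/3$, the $(r,\varphi)$-plane closes up smoothly at $r=1$. The group $\Pi/\langle\sigma\rangle$ acts freely on the $(t,z)$-plane. We thus obtain a closed manifold $(X_0,g_0)$ on which $\Theta$ acts isometrically. The tensor $\Ric(g_0)+3g_0$ is supported in $\frac14\leq\kappa r\leq\frac12$, where it is $O(\delta^3)$ with all derivatives.

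Let $s$ be the distance to the union of the cores $\{r=1\}$. A level set of $r$ has diameter $O(\delta r)$ and volume comparable to $\delta^3r^2\sqrt V$. The curvature of $g_0$ is bounded. So for each fixed small $s_0>0$, volume comparison gives
\begin{equation}\label{e:vol}
\Vol B(p,s_0/2)\geq C^{-1}\delta^3r(p)^3\qquad\text{for $p$ in a tube with }s(p)\geq s_0 .
\end{equation}

\subsection{The Schwarzschild instanton}

Let $S=\R^2\times S^2$ carry the Ricci-flat metric
\[
g_S=\frac{R-1}{R+1}\,d\tau^2+\frac{R+1}{R-1}\,dR^2+(R+1)^2g_{S^2},\qquad R\geq1,\quad\tau\in\R/8\pi\Z .
\]
Write $\hr=R+1$ for the area radius and $\Sigma$ for the $(R,\tau)$-plane. Put $y=Rn$ for $n\in S^2\subset\R^3$. The functions $y_j$ are harmonic. With $\euc=d\tau^2+|dy|^2$ we have
\[
g_S=\euc+2R^{-1}(|dy|^2-d\tau^2)+O(R^{-2}).
\]
The tensors $o_j=\nabla^2y_j$ are trace-free, divergence-free, and annihilated by $L_S$. Computing the Christoffel symbols gives
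\begin{equation}\label{e:o}
o_j=R^{-2}\big(n_j\,d\tau^2+2\,dy_j\,dR-n_j|dy|^2\big)+O(R^{-3}).
\end{equation}
Both expansions may be differentiated. We let $\Theta$ act on $S$ by $y_3\mapsto-y_3$, and we put $\hat o_j=\chi(R/2)\,o_j$.

Fix $\alpha\in(0,1)$. Let $C^{k,\alpha}_\gamma(S)$ be the space of symmetric $2$-tensors of size $O(R^\gamma)$ in the scale-invariant $C^{k,\alpha}$ norm on balls of radius comparable to $R$. For large $R$, these balls are taken after unwrapping the $\tau$-circle.

\begin{proposition}\label{p:S}
The operator $L_S:C^{2,\alpha}_{-1/4}(S)\to C^{0,\alpha}_{-9/4}(S)$ is Fredholm of index zero, and its kernel is spanned by $o_1,o_2,o_3$. On $\Theta$-invariant tensors there is a bounded linear map $f\mapsto(u,\lambda)\in C^{2,\alpha}_{-1/4}(S)\times\R^2$ such that
\[
L_Su=f+\lambda_1\hat o_1+\lambda_2\hat o_2 .
\]
\end{proposition}

\begin{proof}
For $0<\gamma<1$ we have $-\Delta\hr^{-\gamma}\geq\gamma(1-\gamma)\hr^{-\gamma-2}$ on all of $S$. By Kato's inequality, the maximum principle and Schauder estimates, $\nabla^*\nabla:C^{2,\alpha}_{-\gamma}\to C^{0,\alpha}_{-\gamma-2}$ is an isomorphism. The curvature term is $O(R^{-3})$, hence compact. This proves the Fredholm property. Now let $h$ lie in the kernel.

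\emph{Step 1: decay.} The function $\tr h$ and the $1$-form $\dv h$ decay and are annihilated by $\nabla^*\nabla$. So they vanish, and $D\Ric(h)=0$. The isomorphism for $\gamma=\frac34$ gives $\nabla^jh=O(R^{-3/4-j})$ for all $j$. In particular, $h$ differs from its $\tau$-average by a term decaying faster than any power of $R$. The Euclidean Laplacian of the average is $O(R^{-15/4})$. Hence $h=h_\infty/R+O(R^{-7/4})$, with derivatives, for a constant tensor $h_\infty$. The equation $\dv h=0$ forces $h_\infty$ to be a multiple of $d\tau^2$, and then $\tr h=0$ forces $h_\infty=0$. Thus
\begin{equation}\label{e:decay}
\nabla^jh=O(R^{-7/4-j}).
\end{equation}

\emph{Step 2: $h$ is a Lie derivative.} The kernel is a finite-dimensional representation of $O(3)$. So we may assume that $h$ belongs to a single tensor spherical harmonic of degree $\ell$, of even or odd type. We use the Regge--Wheeler--Zerilli theory in its covariant form \cite{MP,ST}. It says that a solution of $D\Ric(h)=0$ is locally of the form $\Lie_vg_S$ on $\{R>1\}$ in each of the following cases.
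\begin{enumerate}
\item[(a)] $\ell\geq2$, and the master function $\Psi$ of $h$ vanishes. This is a smooth function on $\Sigma$, bounded by $C\sum_{j\leq2}\hr^{1+j}\sup_{S^2}|\nabla^jh|$. It satisfies $\Delta_\Sigma\Psi=\mathcal U\Psi$, where, with $\mu=(\ell-1)(\ell+2)$,
\[
\mathcal U_{\rm odd}=\frac{\mu+2}{\hr^2}-\frac6{\hr^3},\qquad
\mathcal U_{\rm even}=\frac{\mu^2(\mu+2)\hr^3+6\mu^2\hr^2+36\mu\hr+72}{\hr^3(\mu\hr+6)^2}.
\]
\item[(b)] $\ell=1$, and $h$ is of even type.
\item[(c)] $\ell=1$, $h$ is of odd type, and its angular momentum vanishes. Here $h$ is the symmetric product of $\hr^2\omega$ with a Killing $1$-form of $S^2$, for a $1$-form $\omega$ on $\Sigma$. The angular momentum is the constant $\hr^4{*d\omega}$.
\item[(d)] $\ell=0$, and the variation of the mass $\frac12\hr(1-|\nabla\hr|^2)$ vanishes. This variation is a constant.
\end{enumerate}
These are local statements. They pass from Lorentzian to Riemannian signature by analytic continuation in $\tau$, since $h$ is real-analytic. See \cite{Kl} for a similar use of master functions in Riemannian signature.

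In case (a), $\Psi\to0$ at infinity by \eqref{e:decay}, and $\mathcal U>0$ because $\hr\geq2$. So $\Psi=0$ by the maximum principle. In case (c), Stokes' theorem and \eqref{e:decay} give $\int_\Sigma d\omega=0$, so the constant is zero. In case (d), the constant is zero by \eqref{e:decay}.

Local solutions of $\Lie_vg_S=h$ correspond to parallel sections $(v,dv^\flat,1)$ of a real-analytic connection. They therefore continue along all paths. As $S$ is simply connected, $h=\Lie_vg_S$ for a global vector field $v$.

\emph{Step 3: the vector field.} We have $\nabla^2v=\Rm*v+O(|\nabla h|)$, so
\begin{equation}\label{e:v}
|\nabla^2v|\leq CR^{-3}|v|+CR^{-11/4}.
\end{equation}
Integration along rays gives $v=O(R)$. Then $\nabla^2v=O(R^{-2})$, so $\nabla v=A+O(R^{-1})$ for a constant matrix $A$. This matrix is skew because $h\to0$, and it annihilates $\partial_\tau$ because $v$ is periodic in $\tau$. After subtracting a Killing field of $S^2$, we may assume that $A=0$. Then $v=O(\log R)$, and \eqref{e:v} improves this to $\nabla v=O(R^{-7/4})$. So $v$ has a limit at infinity. After subtracting a combination of $\partial_\tau$ and the $\nabla y_j$, it tends to zero. But $\nabla^*\nabla v=Bh=0$, and the subtracted fields satisfy the same equation. So the difference vanishes, and $h$ is a combination of the $o_j$.

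Finally, integration by parts shows that the range of $L_S$ annihilates the $o_j$. Since the index is zero, the range is their full annihilator. The tensors $o_1,o_2$ are $\Theta$-invariant and $o_3$ is anti-invariant. By symmetry and analyticity,
\begin{equation}\label{e:gram}
\int_S\langle\hat o_i,o_j\rangle=c_0\delta_{ij}\qquad\text{with }c_0>0.
\end{equation}
This gives the last assertion.
\end{proof}

\section{The glued approximate Einstein metric}\label{s:glue}

\subsection{Inserting the instantons}

The fixed set of $\Theta$ meets each invariant tube in the two solid tori $z=0$ and $z=\kappa l$. We call them \emph{mirrors}, and we let $q$ be the total number of mirrors. The following construction is carried out at each of them.

Put $\vartheta=3\varphi/2$, $x=\delta^{-1}se^{i\vartheta}$, $t'=t/\delta$ and $z'=z/\delta$. In the coordinates $(x,t',z')$ on the universal cover of the tube, $\delta^{-2}g_0$ converges smoothly on bounded sets to the Euclidean metric as $N\to\infty$. Translation by $e$ is the time-one flow of the Killing field
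\begin{equation}\label{e:K}
K=\frac{\kappa\langle e,\sigma\rangle}{|\sigma|}\,\partial_\varphi+\frac{\kappa|e\wedge f|}{|\sigma|}\,\partial_t
=\delta\big((2\pi+o(1))\,\partial_\vartheta+(b+o(1))\,\partial_{t'}\big),
\qquad b=\frac{4\pi|e\wedge f|}{3|e|^2},
\end{equation}
for a suitable sign of $t$. Since $e,\sigma$ is a basis of the lattice, $K$ generates a free circle action on the tube, with global slice $t=0$. So its orbits in the mirror are parametrized by $x$.

Choose a \emph{position} $x$ in the closed unit disc $\mathbb D$, and let $8\pi\beta$ be the length of the corresponding orbit. Put $\varepsilon=\beta/\delta$. Then $\beta$ is comparable to $\delta^2$, and $\varepsilon$ is comparable to $\delta$. Give the orbit space the metric induced by $\delta^{-2}g_0$. Orthonormalize the coordinate frame at the chosen point, and let $a=(a_1,a_2,0)$ be the differential of the logarithm of the orbit length in this frame. By \eqref{e:K}, as a covector on $\mathbb D$,
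\begin{equation}\label{e:a}
a\longrightarrow \tfrac12\,d\log(4\pi^2|x|^2+b^2)\qquad\text{uniformly as }N\to\infty .
\end{equation}

Take normal coordinates on the orbit space in this frame, and trivialize the circle bundle by radial parallel transport. Since $\delta^{-1}K$ converges to a Killing field transverse to the slice, all these data are uniformly smooth. Rescaling by $\varepsilon^{-1}$ gives a chart
\[
(y,\tau)\in\{R=|y|\leq4R_*\}\times\R/8\pi\Z,\qquad R_*=c/\delta,
\]
where $c>0$ is a small fixed constant. In this chart $\Theta$ is $y_3\mapsto-y_3$, and $\beta^{-2}g_0=\euc+P$ with
\begin{equation}\label{e:P}
|P|\leq C\delta R,\qquad|\partial^jP|\leq C_j\delta^j\quad(j\geq1),\qquad
|\partial^j(P-\varepsilon H)|\leq C\delta^2R^{2-j}\quad(j\leq2).
\end{equation}
The linear term is
\begin{equation}\label{e:H}
H=2(a\cdot y)\,d\tau^2+\sum F_{ij}\,y_i\,dy_j\,d\tau ,
\end{equation}
where the bounded skew matrix $F$ comes from the curvature of the circle bundle. For small $c$, the $q$ charts are disjoint and lie in $\{s\leq C\delta\}$.

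\begin{definition}
Given positions $\mathbf x\in\mathbb D^q$, let $X$ be obtained from $X_0$ by replacing the part $\{R\leq2\}$ of each chart with $\{R\leq2\}\subset S$. Define $g=g_0$ outside the charts, and inside them put
\[
\beta^{-2}g=\begin{cases}
g_S+(1-\chi(R/2))P,&R\leq R_*,\\
\euc+P+\chi(R/R_*)(g_S-\euc),&R\geq4 .
\end{cases}
\]
\end{definition}

The two formulas agree where both apply, and $g$ is $\Theta$-invariant.

\begin{lemma}\label{l:top}
The manifold $X$ is the double of a compact connected oriented manifold $W$, with reflection $\Theta$. The boundary of $W$ is the filling of $\partial Z$ along the slopes $e$.
\end{lemma}

\begin{proof}
Each piece of $X$ which meets the fixed set is a double, compatibly with the gluings. A mirror is a trivial circle bundle over a disc, with fibers of class $e$. Removing a neighborhood of one fiber leaves a collar $T^2\times I$. To this we attach the fixed set of $\Theta$ in $\{R\leq2\}\subset S$. That set is the product of a disc with the equator of $S^2$, and the fibers bound discs in it.
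\end{proof}

\subsection{Weighted norms and the error estimate}

On both $X_0$ and $X$, define a scale $\rho$ and a weight $w_0$ by
\[
\rho=\begin{cases}\beta\sqrt{1+R^2}&\text{in the charts},\\ \min\{1,\delta+s\}&\text{elsewhere},\end{cases}
\qquad
w_0=\begin{cases}r^{-3/2}&\text{in the tubes, outside the charts},\\1&\text{in the charts},\\ \delta^{3/2}&\text{outside the tubes}.\end{cases}
\]
On $X$, put $w=(\delta R)^{-1/4}$ in the charts and $w=w_0$ elsewhere. These functions jump by bounded factors only, and $w_0\leq Cw\leq C\delta^{-1/4}$.

Both metrics satisfy $|\nabla^j\Rm|\leq C_j\rho^{-2-j}$. For a weight $\omega$, let $\|h\|_{k,\alpha;\omega}$ be the supremum over $p$ of $\omega(p)^{-1}$ times the scale-invariant $C^{k,\alpha}$ norm of $\exp_p^*h$ on a ball whose radius is a small fixed multiple of $\rho(p)$. Schauder estimates hold uniformly on these balls. We use the following spaces of $\Theta$-invariant symmetric $2$-tensors:
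\[
\|h\|_{\cA}=\|h\|_{2,\alpha;w},\qquad\|f\|_{\cB}=\|f\|_{0,\alpha;\rho^{-2}w}\qquad\text{on }(X,g).
\]
The spaces $\cA_0,\cB_0$ on $(X_0,g_0)$ are defined in the same way, with $w_0$ in place of $w$.

\begin{convention}
Inside a chart, we multiply metrics and their variations by $\beta^{-2}$, and we leave Ricci tensors and elements of $\cB$ or $\cB_0$ unchanged. In these units $\rho$ becomes comparable to $1+R$. In particular, $\|\hat o_j\|_{\cB}\leq C\delta^{1/4}$.
\end{convention}

\begin{lemma}\label{l:error}
The tensor $E=\Ric(g)+3g$ satisfies $\|E\|_{\cB}\leq C\delta$. In each chart,
\begin{equation}\label{e:Efine}
E=\varepsilon\,D\Ric_{g_S}(\hat H)+O(\delta^2)\quad\text{on }\{R\leq R_*\},\qquad \hat H=(1-\chi(R/2))H .
\end{equation}
\end{lemma}

\begin{proof}
Outside the charts, $E=O(\delta^3)$ is supported where $w$ is comparable to $\delta^{3/2}$. On $\{R\leq4\}$ we have $E=O(\delta)$. On $\{R\geq4\}$ put $P'=\chi(R/R_*)(g_S-\euc)$, so that $\partial^jP'=O(R^{-1-j})$. By \eqref{e:P},
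\[
\Ric(\euc+P+P')=\Ric(\euc+P)+\Ric(\euc+P')+O(\delta R^{-2}).
\]
The first term on the right and the cosmological term are both $O(\beta^2)=O(\delta^4)$. The second term is $O(R^{-3})$ and is supported in $R\geq R_*$. So $E=O(\delta R^{-2})$, and the same argument applies to derivatives. This proves the first claim.

For \eqref{e:Efine}, expand $\Ric$ at $g_S$. By \eqref{e:P}, the quadratic terms and the contribution of $P-\varepsilon H$ are $O(\delta^2)$.
\end{proof}

\section{Inverting the linearization modulo obstructions}

\subsection{The estimate on the long Dehn filling}

Write $L_0$ for the operator $L$ of $g_0$.

\begin{lemma}\label{l:gap}
For large $N$, every symmetric $2$-tensor $h$ on $X_0$ satisfies $\|h\|_{L^2}^2\leq C\int\langle L_0h,h\rangle$.
\end{lemma}

\begin{proof}
Put $J=2\int\langle L_0h,h\rangle$. Where $V=r^2-r^{-1}$, the curvature operator of \eqref{e:tube} is diagonal. The $(r,\varphi)$- and $(t,z)$-planes have curvature $-1+r^{-3}$, and the other four coordinate planes have curvature $-1-\frac12r^{-3}$. Hence the largest eigenvalue of $\mathring R$ on trace-free tensors is $1+2r^{-3}$. Elsewhere the sectional curvature is $-1+O(\delta^3)$.

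Koiso's identity \cite{Ko} for $\|d^\nabla h\|^2+\|\dv h\|^2$ gives
\[
\int|\nabla h|^2\geq\int\langle\mathring Rh-\Ric\circ h,h\rangle .
\]
Apply this to the trace-free part of $h$. On multiples of the metric, $2L_0$ is $\nabla^*\nabla+6+O(\delta^3)$. Setting $r^{-3}=0$ outside the tubes, we get
\begin{equation}\label{e:gap1}
J+C\delta^3\|h\|^2_{L^2}\geq\int 2(1-r^{-3})|h|^2 .
\end{equation}
For small $s_1>0$, the Poincar\'e inequality for $\chi(s/s_1)|h|$ on the discs normal to the cores gives
\[
\int_{s\leq s_1}|h|^2\leq Cs_1^2\int|\nabla h|^2+C\int_{s\geq s_1}|h|^2 ,
\]
with $C$ independent of $s_1$. We also have $\int|\nabla h|^2\leq J+C\|h\|_{L^2}^2$. Fix $s_1$ so small that the resulting term $Cs_1^2\|h\|^2_{L^2}$ can be absorbed, and bound $\int_{s\geq s_1}|h|^2$ by \eqref{e:gap1}.
\end{proof}

\begin{proposition}\label{p:outer}
For large $N$, the operator $L_0:\cA_0\to\cB_0$ is invertible, and $\|L_0^{-1}\|\leq C\Lambda^2$.
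\end{proposition}

\begin{proof}
Invertibility follows from Lemma \ref{l:gap}. Let $L_0u=f$ with $\|f\|_{\cB_0}=1$. By Schauder theory it suffices to prove $|u|\leq C\Lambda^2w_0$. Kato's inequality gives
\begin{equation}\label{e:kato}
\Delta|u|\geq-C_0|u|-2|f| ,
\end{equation}
where $C_0$ is a universal curvature bound. Let $T=\{s\leq s_0\}$, for a small $s_0$ to be fixed below, and put $m=\sup_T|u|$.

\emph{Outside $T$.} The volumes of the level sets of $r$ give $\int w_0^2\leq C\delta^3\Lambda$. Moreover,
\[
\int_T\rho^{-2}\leq C\delta^3\int_0^{s_0}\frac{s\,ds}{(\delta+s)^2}+C\beta^2R_*\leq C\delta^3\Lambda .
\]
So Lemma \ref{l:gap} yields $\|u\|_{L^2}^2\leq C\delta^3\Lambda m+C\delta^{3/2}\Lambda^{1/2}\|u\|_{L^2}$, and hence $\|u\|_{L^2}^2\leq C\delta^3\Lambda(1+m)$. Now apply the mean value inequality to \eqref{e:kato} on $B(p,s_0/2)$. It bounds $|u(p)|$ by the $L^2$ average of $u$ and the supremum of $|f|$ on this ball, and it needs only a lower Ricci bound \cite{SC}. With \eqref{e:vol} we obtain
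\begin{equation}\label{e:out}
|u|\leq C\Lambda^{1/2}(1+m)^{1/2}w_0\qquad\text{on }\{s\geq s_0\}.
\end{equation}

\emph{Inside $T$.} The function $A(s)=r^2\sqrt V$ is comparable to $s$. For a function $\phi(s)\geq0$ put
\[
G\phi(s)=\int_s^{s_0}\frac1{A(s')}\int_0^{s'}A(s'')\phi(s'')\,ds''\,ds' ,
\]
so that $-\Delta G\phi=\phi$. Then $\phi_0=G1$ and $\phi_1=G\big((\delta^2+s^2)^{-1}\big)$ satisfy $0\leq\phi_0\leq Cs_0^2$ and $0\leq\phi_1\leq C\Lambda^2$. Fix $s_0$ so that $C_0\phi_0\leq\frac12$. In the charts put
\[
\phi_2=\chi(R/R_*)\log\frac{4R_*}{\sqrt{1+R^2}},
\]
and extend it by zero. On $\R^3$ we have $\Delta\log\sqrt{1+R^2}\geq(1+R^2)^{-1}$. So by \eqref{e:P}, if $c$ is small, then $-\Delta_{g_0}\phi_2\geq\frac12\rho^{-2}$ on $\{R\leq R_*\}$. On the rest of the chart, $\Delta_{g_0}\phi_2=O(\delta^{-2})$ and $s=O(\delta)$. Thus, for a large constant $C_1$, the function $\phi=C_1\phi_1+2\phi_2$ satisfies
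\[
0\leq\phi\leq C\Lambda^2,\qquad-\Delta_{g_0}\phi\geq\rho^{-2}\qquad\text{on }T.
\]
By \eqref{e:kato}, the function $|u|-2\phi-C_0m\phi_0$ is subharmonic on $T$. Together with \eqref{e:out}, this gives
\[
m\leq C\Lambda^{1/2}(1+m)^{1/2}+C\Lambda^2+\tfrac12m .
\]
Hence $m\leq C\Lambda^2$, and \eqref{e:out} finishes the proof.
\end{proof}

\subsection{The estimate on the glued manifold}

For $\lambda\in(\R^2)^q$, let $\lambda\cdot\hat o$ be the tensor on $X$ which equals $\lambda_1\hat o_1+\lambda_2\hat o_2$ in each chart, with the coefficients belonging to that chart.

For fixed $N$, the charts depend smoothly on $\mathbf x\in\mathbb D^q$. By isotopy extension, we may identify the manifolds $X_0$ for different $\mathbf x$ by $\Theta$-equivariant diffeomorphisms which preserve the charts, and likewise the manifolds $X$. Continuity in $\mathbf x$ refers to these identifications.

\begin{proposition}\label{p:inverse}
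For large $N$ there is a linear map $\cB\ni f\mapsto(h,\lambda)\in\cA\times(\R^2)^q$, depending continuously on $\mathbf x$, such that
\[
Lh=f+\lambda\cdot\hat o,\qquad\|h\|_{\cA}+\delta^{1/4}|\lambda|\leq C\Lambda^2\|f\|_{\cB}.
\]
\end{proposition}

\begin{proof}
Let $\|f\|_{\cB}=1$. In each chart, $\chi(R/R_*)f$ has norm at most $C\delta^{-1/4}$ in $C^{0,\alpha}_{-9/4}(S)$. Proposition \ref{p:S} gives $(u_1,\lambda)$ of norm at most $C\delta^{-1/4}$ with
\[
L_Su_1=\chi(R/R_*)f+\lambda\cdot\hat o .
\]
Let $h_1$ be the sum over the charts of $\chi(R/2R_*)u_1$. Then $\|h_1\|_{\cA}\leq C$.

Put $f_2=f+\lambda\cdot\hat o-Lh_1$. On $\{R\leq R_*\}$ this equals $(L_S-L)u_1$. It therefore vanishes for $R\leq2$, and it is $O(R^{-2}(\delta R)^{3/4})$ by \eqref{e:P}. Everywhere else $w$ and $w_0$ are comparable. So we may regard $f_2$ as a tensor on $X_0$, and $\|f_2\|_{\cB_0}\leq C$.

Let $u_2=L_0^{-1}f_2$. Define $h_2=(1-\chi(R/2))u_2$ in the charts and $h_2=u_2$ elsewhere. By Proposition \ref{p:outer}, $\|h_2\|_{\cA}\leq C\Lambda^2$. The remainder $f_2-Lh_2$ is supported in the charts. On $\{R\geq2\}$ the rescaled metrics $g$ and $g_0$ differ by $O(R^{-1})$, and $u_2=O(\Lambda^2)$, both with scale-invariant derivatives. So the remainder is $O(\Lambda^2R^{-3})$, and
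\[
\|f+\lambda\cdot\hat o-L(h_1+h_2)\|_{\cB}\leq C\Lambda^2\sup_{R\geq1}R^{-1}(\delta R)^{1/4}\leq C\delta^{1/4}\Lambda^2 .
\]
For large $N$, a Neumann series removes this error. Every step is linear in $f$ and continuous in $\mathbf x$.
\end{proof}

\section{The obstruction and the proof of the Main Theorem}

\subsection{Solving the equation modulo obstructions}

We use the Einstein operator in Bianchi gauge,
\begin{equation}\label{e:Phi}
\Phi(h)=\Ric(g+h)+3(g+h)+\dv^*_{g+h}B_gh=E+Lh+Q(h).
\end{equation}
The last equality defines $Q$. It consists of terms of the types
\begin{equation}\label{e:Q}
E*h,\qquad h*\nabla^2h,\qquad\nabla h*\nabla h,\qquad\Rm*h*h,
\end{equation}
with coefficients depending smoothly on $h$.

\begin{proposition}\label{p:solve}
For large $N$ there are $h\in\cA$ and $\lambda\in(\R^2)^q$, depending continuously on $\mathbf x\in\mathbb D^q$, such that
\begin{equation}\label{e:solve}
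\Phi(h)=\lambda\cdot\hat o,\qquad\|h\|_{\cA}\leq C\delta\Lambda^2 .
\end{equation}
\end{proposition}

\begin{proof}
Recall that $w\leq C\delta^{-1/4}$. So on the ball of radius $\delta^{1/2}$ in $\cA$, Lemma \ref{l:error} and \eqref{e:Q} give
\[
\|Q(h)-Q(h')\|_{\cB}\leq C\delta^{-1/4}\big(\delta+\|h\|_{\cA}+\|h'\|_{\cA}\big)\|h-h'\|_{\cA}.
\]
Send $h$ to the tensor which Proposition \ref{p:inverse} associates with $f=-E-Q(h)$. On this ball, the map has Lipschitz constant $O(\delta^{1/4}\Lambda^2)$, and it moves $0$ by $O(\delta\Lambda^2)$. The contraction principle applies.
\end{proof}

\subsection{Balancing the instantons}

\begin{proposition}\label{p:force}
In each chart, and for $j=1,2$, the solution of Proposition \ref{p:solve} satisfies
\[
c_0\lambda_j=-64\pi^2\varepsilon\,a_j+O(\delta^{11/8}\Lambda^2),
\]
uniformly in $\mathbf x\in\mathbb D^q$.
\end{proposition}

\begin{proof}
Put $\zeta=\chi(\delta^{1/2}R)$, and pair \eqref{e:solve} with $\zeta o_j$ in $L^2(S,g_S)$. By \eqref{e:gram}, the right-hand side gives $c_0\lambda_j$. On the left we use $o_j=O(R^{-2})$, the fact that the volume element at infinity is comparable to $R^2\,dR$, and the bound
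\[
|h|+R|\nabla h|+R^2|\nabla^2h|\leq C\delta^{3/4}\Lambda^2R^{-1/4}.
\]

\emph{The terms containing $h$.} The tensor $L_S(\zeta o_j)$ is $O(R^{-4})$ and is supported where $R$ is comparable to $\delta^{-1/2}$. Hence
\[
\int\langle L_Sh,\zeta o_j\rangle=\int\langle h,L_S(\zeta o_j)\rangle=O(\delta^{3/4}\Lambda^2\cdot\delta^{1/8}\cdot\delta^{1/2})=O(\delta^{11/8}\Lambda^2).
\]
Next, $(L-L_S)h=O(\delta^{7/4}\Lambda^2R^{-5/4})$ contributes $O(\delta^{7/4}\Lambda^2)$. By \eqref{e:Q} and Lemma \ref{l:error}, $Q(h)=O(\delta^{3/2}\Lambda^4R^{-5/2})$ contributes $O(\delta^{3/2}\Lambda^4)$.

\emph{The term $E$.} The coefficients of $H$ are linear, so $D\Ric_{\euc}(H)=0$ and $D\Ric_{g_S}(\hat H)=O(R^{-2})$. Thus \eqref{e:Efine} gives
\[
\int\langle E,\zeta o_j\rangle=\varepsilon I_j+O(\delta^{3/2}),\qquad I_j=\int_S\langle L_S\hat H-\dv^*B\hat H,\,o_j\rangle .
\]
Since $L_So_j=0$ and $\dv o_j=0$, the integral $I_j$ is a boundary term:
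\[
I_j=\lim_{R\to\infty}\int_{S^1\times S^2_R}\Big(\tfrac12\langle H,\nabla_no_j\rangle-\tfrac12\langle\nabla_nH,o_j\rangle-o_j(BH,n)\Big).
\]
Only the leading Euclidean terms survive in the limit. To leading order, \eqref{e:o} and \eqref{e:H} give
\[
\langle H,o_j\rangle=2R^{-1}(a\cdot n)n_j,\qquad BH=a\cdot dy,\qquad o_j(\,\cdot\,,n)=R^{-2}dy_j .
\]
In particular, $F$ does not contribute. The tensor $H$ and the leading term of $o_j$ are homogeneous of degrees $1$ and $-2$. So the integrand is $-R^{-2}\big(3(a\cdot n)n_j+a_j\big)$ to leading order, and
\[
I_j=-8\pi\,(4\pi a_j+4\pi a_j)=-64\pi^2a_j .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:fill}]
Use the frames of Section \ref{s:glue} to regard $-c_0\lambda/(64\pi^2\varepsilon)$, chart by chart, as a continuous covector field on $\mathbb D^q$. By Proposition \ref{p:force} and \eqref{e:a}, its component on each factor converges uniformly to $\frac12d\log(4\pi^2|x|^2+b^2)$ as $N\to\infty$. So for large $N$, this component is positive on the outward radial vector whenever $|x|=1$ in that factor. The linear homotopy from our field to the radial field therefore has no zero on $\partial(\mathbb D^q)$. By Brouwer degree, there is an $\mathbf x$ with $\lambda=0$.

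For this $\mathbf x$, put $\tilde g=g+h$. Since $\sup|h|\leq C\delta^{3/4}\Lambda^2$, this is a metric and the equation $\Phi(h)=0$ is elliptic. So $\tilde g$ is smooth. By \eqref{e:Phi},
\[
\Ric(\tilde g)+3\tilde g+\tfrac12\Lie_v\tilde g=0
\]
for a vector field $v$. Closed expanding Ricci solitons are Einstein, by the following standard argument. The scalar curvature $\mathsf S$ satisfies
\[
\Delta\mathsf S+2|\Ric|^2+6\mathsf S=v(\mathsf S).
\]
Evaluating at a minimum and using $|\Ric|^2\geq\mathsf S^2/4$ gives $\mathsf S\geq-12$. The trace of the soliton equation gives $\int(\mathsf S+12)=0$. Hence $\mathsf S=-12$ and $|\Ric|^2=36$, which means that $\Ric(\tilde g)=-3\tilde g$.

The reflection $\Theta$ is an isometry of $\tilde g$, so its fixed set is totally geodesic. By Lemma \ref{l:top}, this set bounds $W$ and is the prescribed filling of $\partial Z$. Finally, the tubes have length comparable to $\log N$, so the diameter of $(W,\tilde g)$ tends to infinity with $N$. This gives infinitely many isometry classes.
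\end{proof}

The Main Theorem now follows from Theorem \ref{t:fill} and Proposition \ref{p:Z}.

\begin{thebibliography}{99}

\bibitem{An92} M. Anderson, \emph{Hausdorff perturbations of Ricci-flat manifolds and the splitting theorem}, Duke Math. J. {\bf 68} (1992), 67--82.

\bibitem{An06} M. Anderson, \emph{Dehn filling and Einstein metrics in higher dimensions}, J. Differ. Geom. {\bf 73} (2006), 219--261.

\bibitem{An08} M. Anderson, \emph{A survey of Einstein metrics on $4$-manifolds}, arXiv:0810.4830.

\bibitem{ACRST} M. Anderson, S. Carlip, J. Ratcliffe, S. Surya, S. Tschantz, \emph{Peaks in the Hartle--Hawking wave function from sums over topologies}, Class. Quantum Grav. {\bf 21} (2004), 729--741.

\bibitem{Ba} R. Bamler, \emph{Construction of Einstein metrics by generalized Dehn filling}, J. Eur. Math. Soc. {\bf 14} (2012), 887--909.

\bibitem{Bi} O. Biquard, \emph{D\'esingularisation de m\'etriques d'Einstein. I}, Invent. Math. {\bf 192} (2013), 197--252.

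\bibitem{Bir} J. Birman, \emph{On braid groups}, Comm. Pure Appl. Math. {\bf 22} (1969), 41--72.

\bibitem{BK} S. Brendle, N. Kapouleas, \emph{Gluing Eguchi--Hanson metrics and a question of Page}, Comm. Pure Appl. Math. {\bf 70} (2017), 1366--1401.

\bibitem{CS} A. C.-P. Chu, D. Stern, \emph{A variational construction for Einstein metrics on connected sums of $S^2\times S^2$}, preprint, arXiv:2610.29882.

\bibitem{Kerr} \emph{Einstein metrics on the four-sphere from Kerr}, preprint, arXiv:2612.45232.

\bibitem{FP} J. Fine, B. Premoselli, \emph{Examples of compact Einstein four-manifolds with negative curvature}, J. Amer. Math. Soc. {\bf 33} (2020), 991--1038.

\bibitem{Fo} L. Foscolo, \emph{ALF gravitational instantons and collapsing Ricci-flat metrics on the K3 surface}, J. Differ. Geom. {\bf 112} (2019), 79--120.

\bibitem{Gi} G. Gibbons, \emph{Tunnelling with a negative cosmological constant}, Nucl. Phys. B {\bf 472} (1996), 683--708.

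\bibitem{GH} G. Gibbons, J. Hartle, \emph{Real tunneling geometries and the large-scale topology of the universe}, Phys. Rev. D {\bf 42} (1990), 2458--2468.

\bibitem{HP} C. O. Y. Hui, J. Purcell, \emph{On the geometry of rod packings in the $3$-torus}, arXiv:2212.04662.

\bibitem{Kl} P. Klinger, \emph{Non-degeneracy of Riemannian Schwarzschild--anti de Sitter metrics: Birkhoff-type results in linearized gravity}, arXiv:1806.05023.

\bibitem{Ko} N. Koiso, \emph{Non-deformability of Einstein metrics}, Osaka J. Math. {\bf 15} (1978), 419--433.

\bibitem{KMT} A. Kolpakov, B. Martelli, S. Tschantz, \emph{Some hyperbolic three-manifolds that bound geometrically}, Proc. Amer. Math. Soc. {\bf 143} (2015), 4103--4111.

\bibitem{LeR} P. LeFloch, L. Rozoy, \emph{Schwarzschild--de Sitter space is not rigid}, preprint, arXiv:2611.31019.

\bibitem{LS} M. Li, S. Sun, \emph{Compact toric Einstein four-manifolds}, preprint, arXiv:2610.10425.

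\bibitem{LR} D. Long, A. Reid, \emph{On the geometric boundaries of hyperbolic $4$-manifolds}, Geom. Topol. {\bf 4} (2000), 171--178.

\bibitem{MP} K. Martel, E. Poisson, \emph{Gravitational perturbations of the Schwarzschild spacetime: a practical covariant and gauge-invariant formalism}, Phys. Rev. D {\bf 71} (2005), 104003.

\bibitem{Ma} B. Martelli, \emph{Hyperbolic three-manifolds that embed geodesically}, arXiv:1510.06325.

\bibitem{Oz} T. Ozuch, \emph{Positive Einstein metrics on infinitely many four-manifolds}, preprint, arXiv:2610.08052.

\bibitem{RT} J. Ratcliffe, S. Tschantz, \emph{Gravitational instantons of constant curvature}, Class. Quantum Grav. {\bf 15} (1998), 2613--2627.

\bibitem{Ro} D. Rolfsen, \emph{Knots and links}, Publish or Perish, Berkeley, 1976.

\bibitem{SC} L. Saloff-Coste, \emph{Uniformly elliptic operators on Riemannian manifolds}, J. Differ. Geom. {\bf 36} (1992), 417--450.

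\bibitem{ST} O. Sarbach, M. Tiglio, \emph{Gauge-invariant perturbations of Schwarzschild black holes in horizon-penetrating coordinates}, Phys. Rev. D {\bf 64} (2001), 084016.

\end{thebibliography}
\end{document}
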